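\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,top=24mm,bottom=24mm,left=26mm,right=26mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}

\begin{document}

\title{Non-Wieferich Primes to the Bases Five and Ten}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that $10^{p-1}\not\equiv 1 \pmod{p^2}$ for a positive proportion of the primes $p$. The same holds for the base $5$ and for every base $2^m5^n\neq 1$.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

Wieferich~\cite{Wie} showed that the first case of Fermat's last theorem can fail for a prime exponent $p$ only if $2^{p-1}\equiv 1\pmod{p^2}$. More generally, $p$ is called a \emph{Wieferich prime to the base $a$} if it divides the Fermat quotient
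\begin{equation}
q_p(a):=\frac{a^{p-1}-1}{p}.
\end{equation}
The base $10$ is familiar from decimal fractions, since $p$ divides $q_p(10)$ exactly when $1/p$ and $1/p^2$ have the same period length. The known examples are $3$, $487$ and $56598313$ (see~\cite{BTW}). Such primes are expected to be very rare. Even so, it is an old problem to show, for a given base $a\geq 2$, that infinitely many primes are \emph{not} Wieferich primes. Silverman~\cite{Sil} deduced from the $abc$ conjecture that there are $\gg\log x$ of them up to $x$, and Graves and Murty~\cite{GM} treated primes $p\equiv 1\pmod k$ under the same conjecture.

Bachmann~\cite{Bac} has recently solved the problem for the base $2$. His result was then strengthened to show that more than a third of all primes are non-Wieferich to that base~\cite{Third}, and an analogue for the Fibonacci numbers was proved in~\cite{WSS}. To our knowledge the bases $5$ and $10$ have remained open. We settle them here, with a positive proportion of the primes in place of the $\log x$ given by the $abc$ conjecture.

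\begin{theorem}\label{thm:base}
Let $a=2^m5^n$, where $m$ and $n$ are integers, not both zero. Then
\begin{equation}
\liminf_{x\to\infty}\frac{\#\{p\leq x: a^{p-1}\not\equiv 1 \pmod{p^2}\}}{\pi(x)}>\frac1{350}.
\end{equation}
\end{theorem}

In particular, for a positive proportion of the primes $p$, the decimal period of $1/p^k$ is $p^{k-1}$ times as long as that of $1/p$ for every $k\geq 1$.

Since $q_p(ab)\equiv q_p(a)+q_p(b)\pmod p$, Theorem~\ref{thm:base} is the case $\kappa=0$ of the next statement.

\begin{theorem}\label{thm:main}
Let $\alpha,\beta,\kappa$ be rational numbers with $(\alpha,\beta)\neq(0,0)$. Then the primes $p$ for which the congruence
\begin{equation}\label{eq:exc}
\alpha\, q_p(2)+\beta\, q_p(5)\equiv\kappa\pmod p
\end{equation}
fails have lower density greater than $1/350$ in the set of all primes.
\end{theorem}

Thus $1$, $(q_p(2))_p$ and $(q_p(5))_p$ are linearly independent over $\Q$ in the ring $\prod_p\F_p/\bigoplus_p\F_p$, where Fermat quotients play the role of logarithms (see~\cite{KMS}).

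The proof compares the size of a nonzero rational determinant with its valuations, which are unusually large at the primes satisfying~\eqref{eq:exc}. This general scheme, with harmonic sums standing in for Fermat quotients, is that of the work on the base $2$~\cite{Bac,Third}. Our determinant is an interpolation determinant, a tool from transcendence theory (see Laurent~\cite{Lau}). The difficulty with the prime $5$ is that $\sum_{k<p/5}1/k$ involves the Fibonacci quotient as well as $q_p(5)$ (see Williams~\cite{Wil}), and~\eqref{eq:exc} says nothing about the former. We eliminate it by combining several shifted harmonic sums. This creates additional denominators, which we offset by a $5$-adic gain and by interpolating with polynomials of unequal degrees.

Section~2 recalls the congruences for harmonic sums and constructs the function to be interpolated. In Section~3 we define the determinant, show that it is nonzero, and bound its size. Its valuations at small and at large primes are estimated in Sections~4 and~5, and Theorem~\ref{thm:main} is proved at the end of Section~5. Some remarks follow, and an appendix gives the data for $a=5$ and $a=10$.

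\section{Harmonic Sums and Fermat Quotients}

Let $p>5$ be prime. For $x\in\Z_{(p)}$, let $\langle x\rangle\in\{0,\dots,p-1\}$ be the residue of $x$ modulo $p$, and put
\[
H(x):=\sum_{k=1}^{\langle x\rangle}\frac1k\in\F_p .
\]
Because $\sum_{k<p}1/k=0$ in $\F_p$, we have
\begin{equation}\label{eq:H}
H(-1-x)=H(x),\qquad
H(x)-H(x-1)=\begin{cases}1/x,&\text{if $p\nmid x$},\\ 0,&\text{if $p\mid x$}.\end{cases}
\end{equation}
For a positive integer $d$ prime to $p$, Lerch's congruence~\cite{Ler} states that
\[
d\,q_p(d)\equiv\sum_{k=1}^{p-1}\frac1k\Bigl\lfloor\frac{dk}p\Bigr\rfloor \pmod p .
\]
The residues of $-j/d$ for $0\leq j<d$ are the numbers $\lfloor jp/d\rfloor$ in some order. So Lerch's congruence is the case $x=0$ of
\begin{equation}\label{eq:Hdist}
\sum_{j=0}^{d-1}H\Bigl(x-\frac jd\Bigr)=d\,H(dx)-d\,q_p(d).
\end{equation}
The general case follows, since both sides decrease by $H(x)-H(x-1)$ when $x$ is replaced by $x-1/d$.

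It is convenient to use the $1$-periodic function $\mu(y):=H(-\{y\})$, where $\{y\}$ is the fractional part of the rational number $y\in\Z_{(p)}$. Equations~\eqref{eq:H} and~\eqref{eq:Hdist} give
\begin{equation}\label{eq:mu}
\mu(0)=0,\qquad \mu(-y)=\mu(y),\qquad
\sum_{j=0}^{d-1}\mu\Bigl(y+\frac jd\Bigr)=d\,\mu(dy)-d\,q_p(d).
\end{equation}
These contain the classical values (see~\cite{Leh} for the first two)
\begin{equation}\label{eq:values}
\mu(\tfrac12)=-2q_p(2),\qquad \mu(\tfrac14)=-3q_p(2),\qquad
2\mu(\tfrac15)+2\mu(\tfrac25)=-5q_p(5).
\end{equation}

From now on $\alpha,\beta,\kappa$ are fixed, and implied constants may depend on them. A prime satisfying~\eqref{eq:exc} is called \emph{exceptional}. Multiplying~\eqref{eq:exc} by a nonzero integer affects only finitely many primes, so we may assume that
\[
\alpha=10A-22C,\qquad \beta=5C-5A
\]
for integers $A$ and $C$, not both zero. Put $B:=3A-6C$ and
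\[
\Phi(y):=A\,\mu(y+\tfrac12)+B\,\mu(y)+C\,\mu(y+\tfrac14)+C\,\mu(y-\tfrac14).
\]

\begin{prop}\label{prop:Phi}
We have $\Phi(\frac34)=\Phi(\frac14)$, and for $1\leq j\leq 4$,
\begin{equation}\label{eq:Phi}
\Phi(\tfrac j5)-\Phi(\tfrac14)=\alpha\,q_p(2)+\beta\,q_p(5).
\end{equation}
\end{prop}

\begin{proof}
The function $\Phi$ is even and $1$-periodic, which gives the first claim. The cases $d=2$ and $d=4$ of~\eqref{eq:mu} give
\begin{align*}
\mu(y+\tfrac12)&=2\mu(2y)-\mu(y)-2q_p(2),\\
\mu(y+\tfrac14)+\mu(y-\tfrac14)&=4\mu(4y)-2\mu(2y)-6q_p(2).
\end{align*}
For $y=j/5$ we have $\mu(4y)=\mu(y)$. Since $B-A+4C=2A-2C$, it follows that
\begin{align*}
\Phi(\tfrac j5)&=(2A-2C)\bigl(\mu(\tfrac j5)+\mu(\tfrac{2j}5)\bigr)-(2A+6C)\,q_p(2)\\
&=(5C-5A)\,q_p(5)-(2A+6C)\,q_p(2).
\end{align*}
Also $\Phi(\frac14)=-(3A+3B+2C)\,q_p(2)=-(12A-16C)\,q_p(2)$ by~\eqref{eq:values}. Subtracting gives~\eqref{eq:Phi}.
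\end{proof}

We next pass to a function that does not depend on $p$. Let $\lambda$ run over $\{0,\pm\frac14,\pm\frac12\}$, put $c_0=A$, $c_{\pm1/2}=B/2$ and $c_{\pm1/4}=C$, and define
\begin{equation}
G(y):=\sum_\lambda c_\lambda\,H(y+\lambda-\tfrac12),\qquad
\rho(t):=\sum_\lambda\frac{c_\lambda}{t+\lambda}.
\end{equation}
The rational function $\rho$ is odd. By~\eqref{eq:H}, $G$ is an even function on $\F_p$, and
\begin{equation}\label{eq:Grec}
G(y+1)-G(y)=\rho(y+\tfrac12)
\end{equation}
provided that $p$ divides none of the numbers $y+\lambda+\frac12$. Let
\[
\cB:=\{\tfrac14,\tfrac34,\tfrac15,\tfrac25,\tfrac35,\tfrac45\}.
\]
For fixed rational $x$ and large $p$, the difference $H(x)-\mu(x)$ is the reduction of a fixed rational number, again by~\eqref{eq:H}. Hence for each $b\in\cB$ there is $\delta_b\in\Q$ with $G(b)=\Phi(b)+\delta_b$ for all large $p$.

\begin{definition}
A \emph{node} is a number $y=b+k$ with $b\in\cB$ and $k\in\Z_{\geq0}$. The rational-valued function $g$ on the nodes is given by
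\begin{equation}\label{eq:g}
g(b):=\begin{cases}\delta_b,&\text{if $4b\in\Z$},\\ \delta_b+\kappa,&\text{if $5b\in\Z$},\end{cases}
\qquad g(y+1):=g(y)+\rho(y+\tfrac12).
\end{equation}
The node $b+k$ is \emph{regular} at $p$ if $p$ divides none of the numbers $b+j+\lambda+\frac12$ with $0\leq j<k$.
\end{definition}

If $5b\in\Z$, then $\Phi(1-b)=\Phi(b)$ and $G(1-b)-G(b)=G(1-b)-G(-b)=\rho(\frac12-b)$ for all large $p$. Therefore
\begin{equation}\label{eq:cross}
g(1-b)-g(b)=\rho(\tfrac12-b)\qquad\text{for $b\in\cB$ with $5b\in\Z$}.
\end{equation}

The congruence~\eqref{eq:exc} enters the proof only through the following property of $g$.

\begin{prop}\label{prop:glue}
Let $p$ be a sufficiently large prime, and let $y$ and $y'$ be nodes that are regular at $p$. Then $g(y),g(y')\in\Z_{(p)}$. If $p$ is exceptional and $y^2\equiv y'^2\pmod p$, then $g(y)\equiv g(y')\pmod p$.
\end{prop}

\begin{proof}
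Integrality is clear from~\eqref{eq:g}. If $p$ is exceptional, Proposition~\ref{prop:Phi} gives $g(b)\equiv G(b)-\Phi(\frac14)$ for all $b\in\cB$. By~\eqref{eq:Grec} and~\eqref{eq:g}, the congruence $g(y)\equiv G(y)-\Phi(\frac14)$ then holds at every regular node. Finally, $G(y)$ depends only on $y^2$ modulo $p$.
\end{proof}

\section{The Interpolation Determinant}

Let $N$ be a large multiple of $20$, and put
\begin{equation}
d_0=\frac{39N}{20},\qquad d_1=\frac{33N}{20},\qquad
M=d_0+d_1=\frac{18N}5,\qquad r=d_0-d_1=\frac{3N}{10}.
\end{equation}
Let $\Omega$ consist of the nodes $b+k$ with $k<N+2$ if $4b\in\Z$, and with $k<2N/5+2$ if $5b\in\Z$. It has $M+12$ elements. Consider the matrix whose row indexed by $y\in\Omega$ is
\begin{equation}\label{eq:row}
\bigl(1,\,y^2,\dots,\,y^{2(d_0-1)},\ g(y),\,y^2g(y),\dots,\,y^{2(d_1-1)}g(y)\bigr).
\end{equation}

\begin{prop}
This matrix has rank $M$.
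\end{prop}

\begin{proof}
Otherwise there are even polynomials $P$ and $Q$, not both zero, of degrees at most $2d_0-2$ and $2d_1-2$, such that $P+Qg=0$ on $\Omega$. We have $Q\neq0$, since a nonzero $P$ has fewer than $d_0$ positive zeros. The rational function
\[
R(t):=P(t+\tfrac12)Q(t-\tfrac12)-P(t-\tfrac12)Q(t+\tfrac12)+\rho(t)\,Q(t+\tfrac12)Q(t-\tfrac12)
\]
is odd. By~\eqref{eq:g} it vanishes at the $M+6$ positive numbers $t$ for which both $t\pm\frac12$ lie in $\Omega$. But $t(t^2-\frac14)(t^2-\frac1{16})R(t)$ is an even polynomial of degree at most $2M$. So $R=0$, that is,
\[
\rho(t)=(P/Q)(t-\tfrac12)-(P/Q)(t+\tfrac12).
\]
The residues of the right-hand side add up to zero along each coset of $\Z$. The cosets $\Z$ and $\frac14+\Z$ give $A=C=0$, a contradiction.
\end{proof}

We may therefore fix a subset $\cN\subset\Omega$ of $M$ nodes for which the determinant $D$ of the rows~\eqref{eq:row} is nonzero. For $S\subset\cN$, let $V(S)$ be the product of $|y^2-y'^2|$ over the two-element subsets $\{y,y'\}$ of $S$. Write $V=V(\cN)$, and for every prime $p$ put
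\begin{equation}
e_p:=v_p(D)-\tfrac12v_p(V),
\end{equation}
where $v_p$ is the $p$-adic valuation.

For disjoint $S,T\subset\cN$, put
\[
\Gamma(S,T):=\frac{V(S)\,V(T)}{\prod_{y\in S,\,y'\in T}|y^2-y'^2|},
\]
so that
\begin{equation}\label{eq:square}
V(S)^2\,V(T)^2=V(S\cup T)\,\Gamma(S,T).
\end{equation}
If $|T|\geq|S|$, the classical Cauchy--Vandermonde formula says that $\Gamma(S,T)$ is, up to sign, the determinant whose row indexed by $y'\in T$ has the entries
\begin{equation}\label{eq:CV}
\frac1{y'^2-y^2}\quad(y\in S),\qquad y'^{\,2i}\quad(0\leq i<|T|-|S|).
\end{equation}
Laplace expansion of $D$ along its last $d_1$ columns gives
\begin{equation}\label{eq:Laplace}
D=\sum_{\substack{S\sqcup T=\cN\\ |S|=d_1}}\pm\,V(S)\,V(T)\prod_{y\in S}g(y).
\end{equation}

\begin{prop}\label{prop:upper}
We have
\begin{equation}
\sum_pe_p\log p\leq\frac{r^2}2\log\frac N2+O(N\log N).
\end{equation}
\end{prop}

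\begin{proof}
The left-hand side equals $\log|D|-\frac12\log V$. Let $S,T$ be as in~\eqref{eq:Laplace}, so that $|T|-|S|=r$. In~\eqref{eq:CV} we may replace $y'^{\,2i}$ by any monic polynomial of degree $i$ in $y'^2$. We take the monic Chebyshev polynomial of the interval $[0,(N+2)^2]$, which is bounded there by $2((N+2)^2/4)^i$. The other entries are at most $400$ in absolute value. Hence
\[
\log\Gamma(S,T)\leq r^2\log\frac N2+O(N\log N).
\]
The sum~\eqref{eq:Laplace} has at most $2^M$ terms, and $g(y)=O(\log N)$ on $\Omega$. The result now follows from~\eqref{eq:square}.
\end{proof}

\section{Valuations at Small Primes}

This section concerns the primes $p\leq2N$, whether exceptional or not. Put
\[
m_p:=\Bigl\lfloor\frac{\log(50N)}{\log p}\Bigr\rfloor.
\]
For distinct $y,y'\in\Omega$, the numbers $20(y\pm y')$ and $20(y+\lambda+\frac12)$ are nonzero integers of absolute value at most $50N$. So for large $N$,
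\begin{equation}\label{eq:mp}
v_p(y\pm y')\leq m_p,\qquad v_p(g(y))\geq-m_p\qquad(p\neq2,5).
\end{equation}
For $p=2$ and $p=5$, the valuations of $g(y)$ and $1/(y^2-y'^2)$ are at least $-O(\log N)$. We write $\gamma$ for Euler's constant.

\begin{prop}\label{prop:small}
We have
\begin{equation}
\sum_{\substack{p\leq2N\\ p\neq5}}e_p\log p\geq
\frac{r^2}2\Bigl(\log N-\gamma-2\log2-\frac{\log5}4\Bigr)-\frac{51}{10}N^2-o(N^2).
\end{equation}
\end{prop}

\begin{proof}
By~\eqref{eq:square} and~\eqref{eq:Laplace},
\begin{equation}\label{eq:epmin}
e_p\geq\min_{S,T}\Bigl(\tfrac12v_p(\Gamma(S,T))+\sum_{y\in S}v_p(g(y))\Bigr),
\end{equation}
where $S,T$ are as in~\eqref{eq:Laplace}. Since $v_2(y'^{\,2i})\geq-4i$, the determinant~\eqref{eq:CV} has $2$-adic valuation at least $-2r^2-O(N\log N)$. Thus
\begin{equation}\label{eq:e2}
e_2\geq-r^2-O(N\log N).
\end{equation}

Now let $p\neq2,5$. On the set $Z=\cN\cup(-\cN)$, put $\epsilon(z)=1$ if $|z|\in T$ and $\epsilon(z)=-1$ if $|z|\in S$. Summing over ordered pairs, we have
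\[
4\,v_p(\Gamma(S,T))=\sum_{\substack{z,z'\in Z\\ z'\neq\pm z}}\epsilon(z)\,\epsilon(z')\,v_p(z-z').
\]
As $\sum_z\epsilon(z)=2r$, the Cauchy--Schwarz inequality gives
\[
\sum_{z\equiv z'\ (\mathrm{mod}\ p^k)}\epsilon(z)\,\epsilon(z')
=\sum_{h\ \mathrm{mod}\ p^k}\Bigl(\sum_{z\equiv h}\epsilon(z)\Bigr)^2\geq\frac{4r^2}{p^k}.
\]
On the left, the terms $z'=z$ contribute $2M$, and the terms $z'=-z$ contribute $O(N/p^k+1)$. We remove them and sum over $k\leq m_p$. With~\eqref{eq:mp} and~\eqref{eq:epmin}, this yields
\begin{equation}\label{eq:epsmall}
e_p\geq\sum_{k=1}^{m_p}\Bigl(\frac{r^2}{2p^k}-\frac M4-d_1-O\Bigl(\frac N{p^k}+1\Bigr)\Bigr).
\end{equation}

The prime number theorem gives $\sum_{p^k\leq x}\log p\sim x$ and $\sum_{p^k\leq x}p^{-k}\log p=\log x-\gamma+o(1)$. Hence, summing over $p\leq2N$ with $p\neq2,5$ and over $k\leq m_p$,
\[
\sum\log p=2N+o(N),\qquad
\sum\frac{\log p}{p^k}=\log(2N)-\gamma-\log2-\frac{\log5}4+o(1).
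\]
Since $M/4+d_1=51N/20$, the proposition follows from~\eqref{eq:e2} and~\eqref{eq:epsmall}.
\end{proof}

At the prime $5$ we can do better, because $g$ is close to an integral polynomial on the nodes with denominator $5$.

\begin{prop}\label{prop:five}
We have
\begin{equation}
e_5\geq\frac25N^2-\frac{r^2}2-O(N\log N).
\end{equation}
\end{prop}

\begin{proof}
Write $\cN=X\sqcup Y_1\sqcup Y_2$, where $X$ consists of the nodes with denominator $4$, and $Y_i$ of those with $5y\equiv\pm i\pmod5$. Put $n=|X|$, and note that $|Y_i|=4N/5+O(1)$. To $y\in Y_i$ attach the integer $w=\pm5y$ with $w\equiv i\pmod5$. Let $\nu_i$ be the $5$-adic valuation of the Vandermonde determinant of these integers, and put $\nu=\nu_1+\nu_2$. The Vandermonde determinant of any $m$ integers is divisible by $\prod_{k<m}k!$. Applying this to the integers $(w-i)/5$, we get
\begin{equation}\label{eq:nu}
\nu\geq\sum_{i=1}^2\Bigl(\binom{|Y_i|}2+\sum_{k<|Y_i|}v_5(k!)\Bigr)=\frac45N^2+O(N\log N).
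\end{equation}
For $y,y'$ in the same $Y_i$ we have $v_5(y^2-y'^2)=v_5(w-w')-2$. For $y,y'$ in different parts of the partition this valuation is $-2$. Hence
\begin{equation}\label{eq:v5V}
v_5(V)=v_5(V(X))+\nu-(M^2-n^2)+O(N).
\end{equation}

Put $f(w)=g(|w|/5)$ for $w\equiv i\pmod 5$. By~\eqref{eq:g}, \eqref{eq:cross} and the oddness of $\rho$,
\[
f(w+5)-f(w)=\sum_\lambda\frac{5c_\lambda}{w+5\lambda+\frac52}
\]
for all such $w$, positive or negative. The denominators on the right are $5$-adic units. So for $k\geq1$, the $k$-th difference of $f$ with step $5$ lies in $5^k(k-1)!\,\Z_{(5)}$. By Newton's interpolation formula, $g$ agrees on $Y_i$ with a polynomial in $w$ whose coefficients have valuation at least $-O(\log N)$. It follows that every square matrix with rows indexed by $Y_i$, and with columns of the form $w^{2j}$ or $w^{2j}g$, has a determinant of valuation at least $\nu_i-O(N\log N)$.

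Now expand $D$ by Laplace's rule along the three sets of rows $X$, $Y_1$, $Y_2$. Say that the columns $y^{2j}$ and $y^{2j}g$ have \emph{index} $j$. Consider a term in which $X$ receives $k$ columns containing $g$ and $n-k$ other columns. The minor on $X$ expands as in~\eqref{eq:Laplace}, with generalized Vandermonde determinants in place of $V(S)$ and $V(T)$, where now $S\sqcup T=X$. These are divisible by $V(S)$ and $V(T)$, because $X\subset\Z_{(5)}$. For the same reason,~\eqref{eq:CV} gives $v_5(\Gamma(S,T))\geq-O(N\log N)$. By~\eqref{eq:square}, the minor on $X$ has valuation at least $\frac12v_5(V(X))-O(N\log N)$.

The indices of the columns given to $Y_1$ and $Y_2$ add up to at most
\[
\binom{d_0}2+\binom{d_1}2-\binom k2-\binom{n-k}2\leq\frac{M^2+r^2-n^2}4+O(N).
\]
Since $y^{2j}=5^{-2j}w^{2j}$ on $Y_1\cup Y_2$, we conclude that
\[
v_5(D)\geq\tfrac12v_5(V(X))+\nu-\frac{M^2+r^2-n^2}2-O(N\log N).
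\]
Together with~\eqref{eq:v5V} this gives $e_5\geq\nu/2-r^2/2-O(N\log N)$, and~\eqref{eq:nu} completes the proof.
\end{proof}

\section{Valuations at Large Primes}

For $p>28N+80$, the prime $p$ exceeds the numerators of all the numbers $y\pm y'$ and $y+\lambda+\frac12$ with $y,y'\in\Omega$. So $V$ is a unit and $D$ is integral at $p$, and
\begin{equation}\label{eq:huge}
e_p\geq0\qquad(p>28N+80).
\end{equation}
In the rest of this section $2N<p\leq28N+80$.

Divide $\cN$ into \emph{clusters} according to the value of $y^2$ modulo $p$. Let $\Pi_p$ be the sum of $\lfloor s/2\rfloor$ over the clusters, where $s$ is the size of the cluster. Let $I_p$ be the number of nodes in $\cN$ that are not regular at $p$.

\begin{prop}\label{prop:local}
We have
\begin{equation}
e_p\geq\tfrac12\Pi_p-2I_p-O(1)-
\begin{cases}0,&\text{if $p$ is exceptional},\\ M/2,&\text{otherwise}.\end{cases}
\end{equation}
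\end{prop}

\begin{proof}
Here $m_p\leq1$. So $p^2\mid y^2-y'^2$ for distinct nodes only if $p$ divides both $y$ and $y'$, and at most six nodes of $\cN$ are divisible by $p$. Thus $v_p(V)=\sum\binom s2+O(1)$, the sum being over the clusters.

Expand $D$ by Laplace's rule along the clusters. Take a cluster of $s$ nodes, of which $h$ are not regular, and let $y_0$ be one of its nodes. Suppose first that $p$ is exceptional. By Proposition~\ref{prop:glue} there is $c\in\Z_{(p)}$ such that $v_p(g-c)\geq1$ at the regular nodes of the cluster. At its other nodes $v_p(g-c)\geq-1$. On the cluster, every column of $D$ is a $\Z_{(p)}$-linear combination of the columns
\[
(y^2-y_0^2)^j\qquad\text{and}\qquad(y^2-y_0^2)^j\,(g(y)-c),\qquad j\geq0 .
\]
An $s\times s$ determinant made of $s-k$ distinct columns of the first kind and $k$ of the second has valuation at least
\[
\binom{s-k}2+\binom k2+k-2h=\binom{s-k}2+\binom{k+1}2-2h\geq\Bigl\lfloor\frac{s^2}4\Bigr\rfloor-2h .
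\]
The same bound therefore holds for every $s\times s$ minor of $D$ on this cluster. Since $\lfloor s^2/4\rfloor=\frac12\binom s2+\frac12\lfloor s/2\rfloor$, summing over the clusters proves the claim.

If $p$ is not exceptional, we take $c=0$ and use only that $v_p(g)\geq0$ at the regular nodes. The bound becomes
\[
\binom{s-k}2+\binom k2-h\geq\Bigl\lfloor\frac{s^2}4\Bigr\rfloor-\Bigl\lfloor\frac s2\Bigr\rfloor-2h .
\]
The total loss is at most $\Pi_p\leq M/2$.
\end{proof}

\begin{prop}\label{prop:count}
We have
\begin{equation}
\sum_{2N<p\leq28N+80}\bigl(\tfrac12\Pi_p-2I_p\bigr)\log p\geq\frac{19}4N^2-o(N^2).
\end{equation}
\end{prop}

\begin{proof}
Put $x=p/N$. For $b\in\cB$ we have $\langle b\rangle=b^*p+O(1)$, where $b\mapsto b^*$ is a permutation of $\cB$ that depends on $p$ and preserves denominators. So the node $b+k$ lies at $b^*p+k+O(1)$ in $\Z/p\Z$.

We first bound $I_p$. If $4b\in\Z$, then $4(b+j+\lambda+\frac12)$ is a positive integer not exceeding $4j+7$. So $b+k$ is regular for $k<p/4-O(1)$. Now let $b^*=i/5$. The residues of the numbers $-\lambda-\frac12$ lie within $O(1)$ of multiples of $p/4$, and the first such multiple after $ip/5$ is $ip/4$. So $b+k$ is regular for $k<ip/20-O(1)$. Writing $t_+=\max(t,0)$, we obtain $I_p\leq N\iota(x)+O(1)$, where
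\[
\iota(x)=2\Bigl(1-\frac x4\Bigr)_++\sum_{i=1}^4\Bigl(\frac25-\frac{ix}{20}\Bigr)_+ .
\]
Its integral is
\begin{equation}\label{eq:iota}
\int_2^{28}\iota(x)\,dx=1+\frac9{10}+\frac15+\frac1{30}+0=\frac{32}{15}.
\end{equation}

We turn to $\Pi_p$. Changing the sign of a node does not change its cluster, and we do this whenever $b^*>\frac12$. After scaling by $1/N$, and up to $O(1)$ nodes, the nodes then fill the three arcs
\[
J_0=\Bigl[\frac x4-1,\frac x4+1\Bigr],\qquad
J_1=\Bigl[\frac x5-\frac25,\frac x5+\frac25\Bigr],\qquad
J_2=\Bigl[\frac{2x}5-\frac25,\frac{2x}5+\frac25\Bigr]
\]
of the circle $\mathbb R/x\Z$, with spacing $1/N$. The clusters are the fibres of the map that folds this circle onto $[0,x/2]$ by identifying $t$ with $-t$.

If $x\geq4$, the three arcs lie in $[0,x/2]$, and $J_1$ and $J_2$ do not overlap. Hence $\Pi_p\geq N\varpi(x)-O(1)$, where
\[
\varpi(x)=|J_0\cap J_1|+|J_0\cap J_2|
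=\min\Bigl(\frac45,\Bigl(\frac75-\frac x{20}\Bigr)_+\Bigr)+\Bigl(\frac75-\frac{3x}{20}\Bigr)_+ .
\]
We have
\begin{equation}\label{eq:pi1}
\int_4^{28}\varpi(x)\,dx=\frac{64}5+\frac{32}{15}=\frac{224}{15}.
\end{equation}

Now let $2\leq x\leq4$. The number of clusters of odd size is $M-2\Pi_p$. The folded endpoints of the three arcs are
\[
t_1=1-\frac x4,\quad t_2=\frac{3x}4-1,\quad
t_3=\frac{x-2}5,\quad t_4=\frac{x+2}5,\quad
t_5=\frac{2x-2}5,\quad t_6=\frac{3x-2}5 .
\]
A folded arc covers a general point an odd number of times exactly when that point lies between its folded endpoints. So a general point $t$ is covered an odd number of times in all exactly when an odd number of the $t_i$ are less than $t$. For any division of the $t_i$ into three pairs, the set of such $t$ therefore has measure at most the sum of the three distances. We use
\[
|t_1-t_3|+|t_2-t_5|+|t_4-t_6|=\frac{3x}{10}\qquad\Bigl(2\leq x\leq\frac{28}{11}\Bigr)
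\]
and
\[
|t_1-t_3|+|t_2-t_6|+|t_4-t_5|=
\begin{cases}(14-4x)/5,&\text{if $28/11\leq x\leq28/9$},\\ x/10,&\text{if $28/9\leq x\leq4$}.\end{cases}
\]
Call this bound $\omega(x)$. Its integrals over the three ranges are less than $0.372$, $0.304$ and $0.317$, so $\int_2^4\omega(x)\,dx<1$. On $[2,4]$ we thus have $\Pi_p\geq N\varpi(x)-O(1)$ with $\varpi(x)=\frac12(\frac{18}5-\omega(x))$, and
\begin{equation}\label{eq:pi2}
\int_2^4\varpi(x)\,dx>\frac{31}{10}.
\end{equation}

By the prime number theorem, the sum in the proposition is at least
\[
N^2\int_2^{28}\bigl(\tfrac12\varpi(x)-2\iota(x)\bigr)\,dx-o(N^2).
\]
By~\eqref{eq:iota}, \eqref{eq:pi1} and~\eqref{eq:pi2}, this integral exceeds $\frac{112}{15}+\frac{31}{20}-\frac{64}{15}=\frac{19}4$.
\end{proof}

It remains to compare the lower bounds with the upper bound.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Theta(N)$ be the sum of $\log p$ over the primes $2N<p\leq28N+80$ that are not exceptional. Propositions~\ref{prop:small}, \ref{prop:five}, \ref{prop:local} and~\ref{prop:count}, together with~\eqref{eq:huge}, give
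\begin{multline*}
\sum_pe_p\log p\geq\frac{r^2}2\Bigl(\log N-\gamma-2\log2-\frac54\log5\Bigr)\\
+\Bigl(\frac25\log5-\frac{51}{10}+\frac{19}4\Bigr)N^2-\frac95N\,\Theta(N)-o(N^2).
\end{multline*}
We combine this with Proposition~\ref{prop:upper}. The terms in $\log N$ cancel, and $r^2/2=9N^2/200$. We are left with $\frac95\Theta(N)\geq(\eta-o(1))N$, where
\begin{equation}\label{eq:eta}
\eta=\frac25\log5-\frac7{20}-\frac9{200}\Bigl(\gamma+\log2+\frac54\log5\Bigr)
>0.6437-0.35-0.1477=0.146 .
\end{equation}
Given a large $x$, take for $N$ the largest multiple of $20$ with $28N+80\leq x$. The number of primes up to $x$ for which~\eqref{eq:exc} fails is then at least
\[
\frac{\Theta(N)}{\log x}\geq\Bigl(\frac{5\eta}{252}-o(1)\Bigr)\frac x{\log x}.
\]
Since $\eta>0.144$, we have $5\eta/252>1/350$.
\end{proof}

\section{Concluding Remarks}

The constant $1/350$ has not been optimized, but the margin in~\eqref{eq:eta} is small and both refinements are needed. Without the term $\frac25\log5$ from Proposition~\ref{prop:five}, the constant $\eta$ would be negative. With equal degrees $d_0=d_1$ and the same nodes, it would be $\frac25\log5-\frac{13}{20}=-0.006\ldots$, which is also negative.

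We have not solved the problem for a general base. For a prime $\ell\geq7$, the relation~\eqref{eq:mu} determines only the sum of the $(\ell-1)/2$ values $\mu(j/\ell)$ with $0<j<\ell/2$. Eliminating the others as in Proposition~\ref{prop:Phi} gives $\rho$ more poles, and so there are fewer regular nodes. We do not know whether a positive constant can be obtained in this way for the base $7$.

\appendix
\section{Examples: $a=5$ and $10$}

For $a=5$ we may take $(A,B,C)=(11,3,5)$. Then
\[
\rho(t)=\frac{11}t+\frac{3t}{t^2-\frac14}+\frac{10t}{t^2-\frac1{16}},
\]
and the case $j=1$ of~\eqref{eq:Phi} reads
\begin{equation}\label{eq:ex5}
3\mu(\tfrac15)+11\mu(\tfrac3{10})+5\mu(\tfrac1{20})+5\mu(\tfrac9{20})-14\mu(\tfrac14)-5\mu(\tfrac12)=-30\,q_p(5).
\end{equation}
For $a=10$ we may take $(A,B,C)=(9,-3,5)$. Then
\[
\rho(t)=\frac9t-\frac{3t}{t^2-\frac14}+\frac{10t}{t^2-\frac1{16}},
\]
and
\begin{equation}\label{eq:ex10}
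-3\mu(\tfrac15)+9\mu(\tfrac3{10})+5\mu(\tfrac1{20})+5\mu(\tfrac9{20})-6\mu(\tfrac14)-5\mu(\tfrac12)=-20\,q_p(10).
\end{equation}
For $p=7$ the six values of $\mu$, in the order shown, are $5,0,1,5,1,3$, while $q_7(5)\equiv6$ and $q_7(10)\equiv1$. Both sides of~\eqref{eq:ex5} equal $2$ in $\F_7$, and both sides of~\eqref{eq:ex10} equal $1$.

\end{document}
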